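\documentclass[oneside]{amsart}
\usepackage{amsfonts,amssymb}
\usepackage[english]{babel}

\newcommand{\R}{\mathbb{R}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\pp}{\mathbb{P}}
\newcommand{\kK}{\mathcal{K}}
\newcommand{\kC}{\mathcal{C}}
\newcommand{\kE}{\mathcal{E}}
\newcommand{\kO}{\mathcal{O}}
\newcommand{\id}{\mathrm{id}}
\def\eps{\varepsilon}

\newtheorem{theo}{Theorem}[section]
\newtheorem{lem}[theo]{Lemma}
\newtheorem{prop}[theo]{Proposition}
\newtheorem{cor}[theo]{Corollary}
\newtheorem{rem}[theo]{Remark}

\title[Planar excited Brownian motions]{Planar excited Brownian motions as limits of excited random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
An excited Brownian motion is a real process whose drift is a function of its local time at its current position. We construct its counterpart in the plane, where local times do not exist, and prove that it is the scaling limit of weakly excited random walks on $\Z^2$. The drift is a renormalized polynomial of the local time, that is, a combination of the renormalized multiple self-intersection local times of the process itself. We obtain existence and uniqueness in law up to an explosion time, which is infinite when the polynomial is affine. The convergence requires only a bound on the size of the cookies and the convergence of their geometric averages, and every polynomial arises. In contrast with dimension one, the limit is singular with respect to Wiener measure unless the polynomial is constant. In dimension three and higher, the same scaling produces only Brownian motion with constant drift. Ray--Knight theorems are not available here, and we use Tanaka formulas in H\"older spaces instead.
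\end{abstract}

\maketitle

\section{Introduction}
\subsection{General overview}
A self-interacting random walk chooses each step according to its own past. On the line, many such walks have a scaling limit which still depends on its past. The main tool for proving this is the Ray--Knight method developed by T\'oth \cite{T}; see \cite{KMP,KMMP} for recent results. This method is specific to dimension one. In higher dimensions, the invariance principles known to us for processes driven by their local time have Gaussian limits. This is the case for the excited random walk \cite{BeR} and for the weakly self-repelling Brownian polymer in the plane \cite{CG}. Non-Gaussian planar limits do occur for polymer measures of Edwards type \cite{V,BS}, but these are obtained by reweighting paths of a given length, and not from a dynamics.

Norris, Rogers and Williams \cite{NRW} started from a model of self-avoiding Brownian motion in $\R^d$. After specializing and simplifying it in dimension one, they arrived at equations of the form
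\begin{equation}\label{EBM1}
dY_t=dB_t+\varphi(L_t^{Y_t})\,dt,
\end{equation}
where $L$ is the local time of $Y$. Raimond and Schapira \cite{RS1} called $Y$ an excited Brownian motion. They proved in \cite{RS2} that, for bounded Lipschitz $\varphi$, it is the scaling limit of excited (or cookie) random walks on $\Z$ with weak cookies. Excited random walks were however introduced on $\Z^d$ \cite{BW}, and for $d\ge2$ equation \eqref{EBM1} has no meaning. Equations with a singular self-interaction have been solved on the line by Giles and Gr\"afner \cite{GG}, and by Friesen \cite{Fr} for Volterra noises with a sufficiently regular self-intersection measure. To our knowledge there is no such result for a Dirac interaction and a planar Brownian noise.

\vspace{0.2cm}
We determine here what replaces \eqref{EBM1} in every dimension $d\ge2$. In the plane the limit is still self-interacting, but $\varphi$ has to be a polynomial, renormalized by infinite constants. The simplest case is the equation
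\begin{equation}\label{affine}
X_t=B_t+bt+\lambda\,\gamma_1(X)_t,\qquad b,\lambda\in\R^2,
\end{equation}
where $\gamma_1(X)$ is the renormalized self-intersection local time of the unknown process $X$. Equation \eqref{EBM1} is solved by Girsanov's theorem. This is impossible for \eqref{affine}, since its solution turns out to be singular with respect to Wiener measure. For $d\ge3$ the interaction disappears in the limit.

Several ingredients come from earlier work. For Brownian motion, renormalized self-intersection local times are due to Varadhan \cite{V}, Rosen \cite{Ro2} and Dynkin \cite{Dy}, and their study through Tanaka formulas to Rosen \cite{Ro1} and Yor \cite{Y}. That they govern functionals of the local times of the simple random walk, such as its range, was shown by Le Gall \cite{LG}, Dynkin \cite{Dy}, and Bass and Rosen \cite{BR}. In all these works the path is given, whereas here it is driven by these functionals. Our uniqueness argument is a variant of the generalized couplings of Kulik and Scheutzow \cite{KS}; see also \cite{BM}.

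\subsection{Description of the results}
Let $d\ge2$. For each $n$, a sequence of cookies $f_n:\N=\{0,1,\dots\}\to\R^d$ is given. We always assume that for some fixed $\alpha\ge0$ and all large $n$,
\begin{equation}\label{size}
|f_n|_\infty\le(\log n)^\alpha .
\end{equation}
The associated excited random walk $(X_j,j\ge0)$ on $\Z^d$ starts from $0$. With $\ell_j:=\#\{i<j: X_i=X_j\}$, it satisfies
$$\pp[X_{j+1}-X_j=e\mid X_0,\dots,X_j]=\frac1{2d}+\frac{e\cdot f_n(\ell_j)}{2\sqrt n}$$
for each of the $2d$ unit vectors $e$. Its mean step is thus $f_n(\ell_j)/\sqrt n$. Set $X^{(n)}(j/n):=X_j/\sqrt n$, and interpolate linearly. The cookies will matter only through their geometric averages
$$F_n(g):=\sum_{i\ge0}f_n(i)\,\frac{g^i}{(1+g)^{i+1}},\qquad g>0 .$$

\vspace{0.2cm}
We turn to the continuous model, with $d=2$. Throughout, a planar Brownian motion $B$ starts from $0$ and has generator $\frac14\Delta$, like the limit of the simple random walk. Fix a smooth radial probability density $q$, supported in the unit disc and positive on $\{|x|\le1/2\}$. For $0<r\le1$ set
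$$q_r:=r^{-2}q(\cdot/r),\qquad G_r:=-\tfrac2\pi\log|\cdot|*q_r,\qquad h_r:=G_r(0)=h_1+\tfrac2\pi\log\tfrac1r .$$
A continuous path $\omega$ defines an operator on locally bounded functions of time by
$$(\kK_rD)(t):=\int_0^tq_r(\omega_t-\omega_s)D(s)\,ds .$$
In particular $(\kK_r1)(t)$ is the regularized local time of $\omega$ at its current position. For a polynomial $P(u)=\sum_kp_ku^k$ with coefficients in $\R^2$, set
$$\beta^r(\omega):=\sum_kp_k(\kK_r-h_r)^k1,\qquad \gamma^r_P(\omega)_t:=\int_0^t\beta^r_s(\omega)\,ds .$$
We write $\gamma_P$ for the limit as $r\to0$, when it exists, and $\gamma_k$ when $P(u)=u^k$. For Brownian motion, $\gamma_k$ is the renormalized $(k+1)$-fold self-intersection local time. We consider the equation
\begin{equation}\label{EDS}
X=B+\gamma_P(X).
\end{equation}
Denote by $\|\cdot\|_{\kappa,t}$ the $\kappa$-H\"older seminorm on $[0,t]$. A \emph{solution} of \eqref{EDS} consists of a filtered space satisfying the usual conditions, a Brownian motion $B$ for this filtration, a stopping time $\zeta\in(0,\infty]$, and a continuous adapted process $X=B+\psi$ on $[0,\zeta)$, such that:
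\begin{enumerate}
\item[(a)] $\|\psi\|_{3/4,t}$ is finite for $t<\zeta$, and tends to infinity as $t\uparrow\zeta$ if $\zeta<\infty$;
\item[(b)] for every $T$, $\sup_{t\le T}|\psi_t-\gamma_P^r(X)_t|\to0$ in probability on $\{T<\zeta\}$.
\end{enumerate}
Its law is the family of measures $\pp[X|_{[0,T]}\in\cdot\,,\ \zeta>T]$, $T>0$. We say that continuous processes $Z^n$ \emph{converge to $X$ up to explosion} if
$$\liminf_n\E[H(Z^n)]\ge\E[H(X);\,\zeta>T]$$
for every $T$ and every bounded Lipschitz $H\ge0$ on $C([0,T],\R^2)$. When $\zeta=\infty$ a.s., this is the usual convergence in law (apply it also to $\sup H-H$).

\begin{theo}\label{theo1}
For every polynomial $P$, equation \eqref{EDS} has a solution, which is unique in law. The process $X-B$ is H\"older of every order less than $1$ on compact subsets of $[0,\zeta)$. As $r\to0$, the solutions of the regularized equations $X^r=B+\gamma^r_P(X^r)$ converge to $X$ up to explosion. If $\deg P\le1$, then $\zeta=\infty$ a.s.
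\end{theo}

\noindent We call $X$ the \emph{planar excited Brownian motion} associated to $P$. Its law does not depend on $q$ (Remark \ref{remq}). Now let $\gamma_{\rm E}$ be Euler's constant and set
$$g_n:=\frac{\log(8n)+2\gamma_{\rm E}}{\pi}-1 .$$
Our main result is the following invariance principle.

\begin{theo}\label{theo2}
Let $d=2$. Assume \eqref{size}, and assume that
$$P(u):=\lim_{n\to\infty}F_n(g_n+u)$$
exists for every $u\in\R$. Then $P$ is a polynomial of degree at most $\alpha$, and $X^{(n)}$ converges up to explosion to the planar excited Brownian motion associated to $P$. In particular, if $\deg P\le1$, then
$$(X^{(n)}(t),t\ge0)\quad\mathop{\Longrightarrow}_{n\to\infty}^{\mathcal L}\quad(X_t,t\ge0).$$
\end{theo}

\noindent The first example below is the planar version of the theorem of \cite{RS2}, with the same regularity assumption on $\varphi$. The second is a Benjamini--Wilson walk facing an opposite drift, a model studied by Holmes \cite{H} for fixed parameters. The third shows that all the processes of Theorem \ref{theo1} are limits of excited random walks.

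\begin{cor}\label{cor1}
Let $d=2$.
\begin{enumerate}
\item[(i)] Let $\varphi:[0,\infty)\to\R^2$ be bounded and Lipschitz, with $\int_0^\infty\varphi(x)e^{-x}dx=0$, and let $f_n(i)=g_n\varphi(i/g_n)$. Then $X^{(n)}$ converges in law to the solution of \eqref{affine}, with
$$b=\frac12\int_0^\infty(x-1)\varphi'(x)e^{-x}dx,\qquad\lambda=\int_0^\infty x\varphi'(x)e^{-x}dx .$$
\item[(ii)] Let $b,\lambda\in\R^2$ and $f_n(i)=b+\lambda(1+g_n)-\lambda(1+g_n)^21_{\{i=0\}}$. Then $X^{(n)}$ converges in law to the solution of \eqref{affine}.
\item[(iii)] Every polynomial of degree $k$ is obtained in Theorem \ref{theo2} with $k+1$ cookies per site.
\end{enumerate}
\end{cor}

\noindent The last two results show that the renormalized drift does not vanish in the plane, and that the plane is the last dimension where this happens.

\begin{theo}\label{theo3}
If $P$ is not constant, then for every $T>0$ the law of $X|_{[0,T]}$ on $\{\zeta>T\}$ is singular with respect to the law of $B|_{[0,T]}$. Moreover, distinct polynomials give distinct laws.
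\end{theo}

\begin{prop}\label{prop3}
Let $d\ge3$, and let $g$ be the expected number of returns to the origin of the simple random walk on $\Z^d$. Under \eqref{size}, $(X^{(n)}(t)-tF_n(g),t\ge0)$ converges in law to a Brownian motion with generator $\frac1{2d}\Delta$.
\end{prop}

\noindent We do not know whether $\zeta$ can be finite when $\deg P\ge2$, nor whether pathwise uniqueness holds for \eqref{EDS}.

\vspace{0.2cm}
\noindent Section \ref{secloc} constructs $\gamma_P$ for Brownian motion plus an arbitrary adapted H\"older process. Theorems \ref{theo1} and \ref{theo2} are proved in Sections \ref{sec1} and \ref{sec2}, Corollary \ref{cor1} and Proposition \ref{prop3} in Section \ref{seccor}, and Theorem \ref{theo3} in Section \ref{sec3}.

\section{The local time of a perturbed Brownian motion}\label{secloc}
Fix $T>0$. We write $\|\cdot\|_\kappa$ for $\|\cdot\|_{\kappa,T}$, and $[\Psi]_{\kappa,p}$ for the $L^p$ norm of the random variable $\|\Psi\|_\kappa$. The processes $\psi$ and $\Psi$ always start from $0$, and are extended by $0$ to negative times. For a constant $K\ge1$, we call $Z=B+\psi$ \emph{$K$-admissible} if $\psi$ is adapted to a filtration for which $B$ is a Brownian motion, and $\|\psi\|_{3/4}\le K$.

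Constants $C$ may depend on $T$, $q$, $P$ and on the exponents, but never on $K$, on the scales, or on the probability space. We use Young's inequality in the following form: for $\kappa\in[3/4,1]$,
\begin{equation}\label{young}
\Big|\int_s^tw_u\,d\Psi_u\Big|\le C\Big(|w_s|+(t-s)^{1/3}\sup_{s\le u<v\le t}\frac{|w_v-w_u|}{(v-u)^{1/3}}\Big)\|\Psi\|_\kappa(t-s)^\kappa .
\end{equation}

\subsection{Occupation of small discs}
For a path $\omega$ and an interval $I\subset[0,T]$, set
$$M_r(\omega;I):=\sup_{x\in\R^2}r^{-2}\,\mathrm{Leb}\{s\in I:|\omega_s-x|\le r\},$$
and $M_r(\omega):=M_r(\omega;[0,T])$. Then $M_r\le Tr^{-2}$. Covering discs by smaller discs gives, with an absolute constant $C$,
\begin{equation}\label{cover}
M_\rho(\omega;I)\le CM_r(\omega;I)\ \text{ if }\rho\ge r,\qquad M_r(\omega';I)\le CM_r(\omega;I)\ \text{ if }\sup_I|\omega-\omega'|\le r .
\end{equation}

\begin{lem}\label{lemIto}
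There are constants $c_0\in(0,1/2]$ and $C_0$, depending only on $q$, with the following property. Let $Y=B+\int_0^\cdot\beta_s\,ds$, where $\beta$ is progressively measurable and bounded by a constant $D\ge1$. Let $I\subset[0,T]$ be an interval and let $0<r\le\rho\le c_0/D$. Then for all $p\ge1$ and $\eta>0$,
$$\big\|\big(M_r(Y;I)-C_0M_\rho(Y;I)\big)^+\big\|_{L^p}\le Cr^{-\eta}.$$
\end{lem}
\begin{proof}
Write $M_a=M_a(Y;I)$, $L=\log(1/r)$ and $G=G_r-G_\rho$. Then $\frac14\Delta G=q_\rho-q_r$. Since $q$ is radial, $G$ vanishes outside the disc of radius $\rho$. Moreover $|\nabla G(y)|\le C/(|y|+r)$ and $|G|\le CL$. A decomposition into dyadic annuli and \eqref{cover} give, for every $x$,
$$\int_I|\nabla G(Y_s-x)|\,ds\le C\rho M_r,\qquad\int_I|\nabla G(Y_s-x)|^2\,ds\le CLM_r .$$
Let $N^x:=\int_I\nabla G(Y_s-x)\cdot dB_s$. By It\^o's formula,
$$\int_Iq_r(Y_s-x)\,ds\le C(M_\rho+L+D\rho M_r)+|N^x| .$$
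Up to a constant factor, $M_r$ is at most the supremum of the left-hand side over $x\in\frac r2\Z^2$. Set $\Theta^x:=(|N^x|-cL^{-1}\langle N^x\rangle)^+$. If $c$ and $c_0$ are small enough, the terms proportional to $M_r$ can be absorbed, and we get
$$M_r\le C_0M_\rho+CL+C\sup_{x\in\frac r2\Z^2}\Theta^x .$$
The exponential supermartingale inequality gives $\pp[\Theta^x>y]\le2e^{-2cy/L}$. Also $\Theta^x=0$ unless $|x|\le1+T/r+\sup_{[0,T]}|B|$. By the Cauchy--Schwarz inequality, $\E\sum_x(\Theta^x)^m\le C_mL^mr^{-4}$ for every $m$. It remains to take $m$ large.
\end{proof}

\begin{lem}\label{lemM}
If $Z$ is $K$-admissible, then $\|M_r(Z)\|_{L^p}\le CK^{16}r^{-\eta}$ for all $r\le1$, $p\ge1$ and $\eta>0$.
\end{lem}
\begin{proof}
Let $r\le r_0:=c_0^6K^{-8}$ and $\delta=(r/K)^{4/3}$. Set $\psi^\delta_t:=\delta^{-1}\int_{t-\delta}^t\psi_s\,ds$. Then $|\psi^\delta-\psi|\le r$, and the derivative of $\psi^\delta$ is bounded by $D=K^{4/3}r^{-1/3}$. Since $\sqrt r\le c_0/D$, Lemma \ref{lemIto} applied to $B+\psi^\delta$ and \eqref{cover} give
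$$\|M_r(Z)\|_{L^p}\le C\|M_{\sqrt r}(Z)\|_{L^p}+Cr^{-\eta}.$$
We iterate until the scale exceeds $r_0$, and then use $M_\rho\le T\rho^{-2}$. This takes at most $1+\log_2\log_2(1/r)$ steps, so that
$$\|M_r(Z)\|_{L^p}\le C(\log(1/r))^C(r_0^{-2}+r^{-\eta}).$$
As $\eta$ is arbitrary, the lemma follows.
\end{proof}

\begin{lem}\label{lemY}
Let $Z$ be $K$-admissible and $0<a\le1$. There is a random variable $\Xi_a\ge1$, with $\|\Xi_a\|_{L^p}\le CK^Ca^{-\eta}$ for all $p\ge1$ and $\eta>0$, such that:
\begin{enumerate}
\item[(i)] $|Z_t-Z_s|\le\Xi_a\,a\,(|t-s|/a^2)^{1/3}$ whenever $|t-s|\le a^2$;
\item[(ii)] for all $\kappa\in[3/4,1]$, all $\Psi$, and all $C^1$ functions $w$ supported in a disc of radius $a$, with $|w|\le1$ and $|\nabla w|\le1/a$,
$$\sup_{t\le T}\Big|\int_0^tw(Z_s)\,d\Psi_s\Big|\le\Xi_a\,a^{2\kappa}\|\Psi\|_\kappa .$$
\end{enumerate}
\end{lem}
\begin{proof}
Let $\Upsilon\ge1$ be the smallest constant for which (i) holds. For small $\eta$ we have $\Upsilon\le1+\|Z\|_{1/2-\eta}\,a^{-2\eta}$. Cut $[0,T]$ into blocks of length $a^2$, the last one being possibly shorter. By \eqref{young}, a block, or part of a block, contributes at most $C\Upsilon a^{2\kappa}\|\Psi\|_\kappa$ to the integral. It contributes nothing unless $Z$ visits the support of $w$ during this block. In that case $Z$ spends the whole block in the concentric disc of radius $2\Upsilon a$. By \eqref{cover} there are at most $1+C\Upsilon^2M_a(Z)$ such blocks. So we can take $\Xi_a=C\Upsilon^3(1+M_a(Z))$, and Lemma \ref{lemM} gives the moment bound.
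\end{proof}

\subsection{A Tanaka formula and the renormalization}
Given an admissible $Z$, define for $\Psi$ H\"older of order at least $3/4$,
$$(A_r\Psi)_t:=\int_0^t\Big(\int_0^uq_r(Z_u-Z_s)\,d\Psi_s\Big)du-h_r\Psi_t .$$
If $\Psi=\int_0^\cdot D$, then $A_r\Psi=\int_0^\cdot(\kK_r-h_r)D$. Hence $\gamma^r_P(Z)=P(A_r)\,\id$, where $\id_t=t$. The next proposition is the basic estimate of this paper.

\begin{prop}\label{propA}
Let $3/4\le\kappa'<\kappa\le1$, and let $Z$ be $K$-admissible. If $\Psi$ is adapted and $\|\Psi\|_\kappa$ has moments of all orders, then $A_r\Psi$ converges as $r\to0$ to an adapted process $A\Psi$. For all $p\ge1$ and $\eta>0$ there is $p'$ such that, for all $r\le1$,
\begin{align}
[A_r\Psi]_{\kappa',p}+[A\Psi]_{\kappa',p}&\le CK^C\,[\Psi]_{\kappa,p'},\label{Abound}\\
[A\Psi-A_r\Psi]_{\kappa',p}&\le CK^C\,r^{2(\kappa-\kappa')-\eta}\,[\Psi]_{\kappa,p'}.\label{Arate}
\end{align}
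\end{prop}
\begin{proof}
Let $a/2\le a'\le a\le1$, $U:=(A_{a'}-A_a)\Psi$ and $G:=G_{a'}-G_a$. The function $G$ is smooth and supported in the disc of radius $a$, and
$$|\nabla^jG|\le C_ja^{-j},\qquad\tfrac14\Delta G=q_a-q_{a'},\qquad G(0)=h_{a'}-h_a .$$
Set $\Phi_t(x):=\int_0^tG(x-Z_s)\,d\Psi_s$ and $V:=\Xi_aa^{2\kappa}\|\Psi\|_\kappa$. By Lemma \ref{lemY},
\begin{equation}\label{Phi}
|\nabla^j\Phi_t(x)|\le Ca^{-j}V\qquad\text{for }j\le2,\ t\le T,\ x\in\R^2 .
\end{equation}
We claim that
\begin{equation}\label{tanaka}
U_t=-\Phi_t(Z_t)+\int_0^t\nabla\Phi_u(Z_u)\cdot dB_u+\int_0^t\nabla\Phi_u(Z_u)\cdot d\psi_u .
\end{equation}
When $\psi$ and $\Psi$ are $C^1$, this is It\^o's formula for $\Phi_t(Z_t)$, since $(\partial_t\Phi_t)(Z_t)=G(0)\Psi'_t$. In general, replace them by their adapted averages $\psi^\delta$ and $\Psi^\delta$, defined as in Lemma \ref{lemM}. These converge in the H\"older norm of order $7/10$ as $\delta\to0$. The Young integrals converge because $7/10+1/3>1$, and the It\^o integral converges because its integrand converges uniformly. This proves \eqref{tanaka}.

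For $0\le v-u\le a^2$, we get from \eqref{Phi}, Lemma \ref{lemY}(i) and \eqref{young} that
\begin{align*}
|\nabla\Phi_v(Z_v)-\nabla\Phi_u(Z_u)|&\le Ca^{-2}V|Z_v-Z_u|+\Big|\int_u^v\nabla G(Z_u-Z_s)\,d\Psi_s\Big|\\
&\le Ca^{-1}\Xi_aV\,\big((v-u)/a^2\big)^{1/3}.
\end{align*}
So by \eqref{young} again, an interval of length at most $a^2$ contributes at most $CK\Xi_aVa^{1/2}$ to the last integral in \eqref{tanaka}.

Now let $\kappa'<\kappa''<\kappa$, $p\ge2$ and $\tau=t-s$. If $\tau\ge a^2$, then \eqref{tanaka} and the Burkholder--Davis--Gundy inequality give
$$\|U_t-U_s\|_{L^p}\le CK\|\Xi_aV\|_{L^p}\big(1+\tau^{1/2}a^{-1}+\tau a^{-3/2}\big)\le CK\|\Xi_aV\|_{L^p}\,(\tau/a^2)^{\kappa''}.$$
Here we used that $\tau a^{-3/2}\le T^{1/4}(\tau/a^2)^{3/4}$. If $\tau\le a^2$, the definition of $U$ and \eqref{Phi} give directly
$$|U_t-U_s|\le C\tau a^{-2}V+C\tau^\kappa\|\Psi\|_\kappa\le CV(\tau/a^2)^{\kappa''}.$$
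In both cases,
$$\|U_t-U_s\|_{L^p}\le CK^Ca^{2(\kappa-\kappa'')-\eta}\,[\Psi]_{\kappa,2p}\;\tau^{\kappa''}.$$
Take $\kappa''$ close to $\kappa'$ and then $p$ large. Kolmogorov's criterion shows that $U$ satisfies the bound \eqref{Arate} with $a$ in place of $r$. Summing over dyadic scales gives the convergence and \eqref{Arate}. Finally, Lemma \ref{lemY} with $a=1$ bounds $A_1\Psi$, and \eqref{Abound} follows.
\end{proof}

\noindent The operator $A$ is linear. Like $A_r$, it is \emph{causal}: up to a stopping time $\sigma$, the process $A\Psi$ is not changed if $\psi$ and $\Psi$ are modified after $\sigma$.

\begin{cor}\label{corgamma}
If $Z$ is $K$-admissible, then $\gamma_P(Z)=P(A)\,\id$ exists. For all $\kappa\in[3/4,1)$, $p\ge1$ and $\eta>0$,
$$[\gamma_P(Z)]_{\kappa,p}\le CK^C,\qquad[\gamma_P(Z)-\gamma^r_P(Z)]_{\kappa,p}\le CK^Cr^{2(1-\kappa)-\eta}.$$
In particular $\gamma^r_P(Z)$ converges almost surely along $r=2^{-j}$.
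\end{cor}
\begin{proof}
Write $A^k-A_r^k=\sum_{j<k}A_r^j(A-A_r)A^{k-1-j}$. By \eqref{Abound}, each factor $A$ or $A_r$ costs an arbitrarily small amount of H\"older regularity. Apply \eqref{Arate} to the factor $A-A_r$, between an exponent close to $1$ and an exponent close to $\kappa$.
\end{proof}

\begin{rem}\label{remq}
\emph{The proof of Proposition \ref{propA} applies unchanged if $G$ is the difference of the potentials of two radial mollifiers at the same scale $a$. So $A$ and $\gamma_P$ do not depend on $q$.}
\end{rem}

\section{Proof of Theorem \ref{theo1}}\label{sec1}
For a process $Z=B+\psi$, set
$$\zeta_K:=\inf\{t:\|\psi\|_{3/4,t}\ge K\},\qquad Z^K:=B+\psi(\cdot\wedge\zeta_K).$$
Then $Z^K$ is $K$-admissible. If $X$ is a solution of \eqref{EDS}, then $\psi=\gamma_P(X^K)$ on $[0,\zeta_K]$, and $\zeta_K\uparrow\zeta$. Corollary \ref{corgamma} then gives the H\"older regularity claimed in the theorem. Consequently $t\mapsto\|\psi\|_{3/4,t}$ is continuous on $[0,\zeta)$, and equals $K$ at time $\zeta_K$ when this time is finite.

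The operator norm of $\kK_r$ on $L^\infty[0,t]$ is at most $CM_r(\omega;[0,t])$. If $\omega$ is modified by at most $\theta r$ on $[0,t]$, with $\theta\le1$, then $\kK_r$ changes by at most $C\theta M_r(\omega;[0,t])$ in this norm. So for the modified path $\omega'$,
\begin{equation}\label{lip}
|\beta^r_t(\omega)-\beta^r_t(\omega')|\le C\theta\big(1+|h_r|+M_r(\omega;[0,t])\big)^{\deg P}.
\end{equation}
In particular, for fixed $r$, the functional $\beta^r$ is bounded and Lipschitz on bounded time intervals. For every continuous $w$, the equation $y=w+\gamma^r_P(y)$ therefore has a unique solution $y=S_r(w)$, and $y|_{[0,t]}$ depends only on $w|_{[0,t]}$. Note that $X^r=S_r(B)$.

\subsection{A compactness criterion}
The following proposition will be used both for the existence and for the convergence of the walks.

\begin{prop}\label{propcomp}
Let $Z^n=B^n+\psi^n$, where $B^n$ is a Brownian motion and $\psi^n$ is adapted and locally Lipschitz. Define $\zeta^n_K$ and $Z^{n,K}$ as above. Assume that for all $K$ and $T$,
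\begin{equation}\label{hyp}
\|\psi^n-\gamma_P(Z^{n,K})\|_{3/4,\,\zeta^n_K\wedge T}\to0\quad\text{in probability}.
\end{equation}
Then every subsequence has a further subsequence which converges up to explosion to a solution of \eqref{EDS}.
\end{prop}
\begin{proof}
Let $\kC$ be the Polish space obtained as the closure of the smooth paths starting from $0$ for the seminorms $\|\cdot\|_{3/4,T}$, $T\in\N$. By Corollary \ref{corgamma} with $\kappa=4/5$, the processes $\gamma_P(Z^{n,K})(\cdot\wedge\zeta^n_K)$ are tight in $\kC$. By \eqref{hyp}, so are the processes $\psi^{n,K}:=\psi^n(\cdot\wedge\zeta^n_K)$. Along a subsequence,
$$\big(B^n,(\psi^{n,K},\zeta^n_K)_{K\in\N^*}\big)\ \Longrightarrow\ \big(B,(\psi^K,s_K)_{K\in\N^*}\big),$$
with $\psi^K\in\kC$ and $s_K\in[0,\infty]$.

The following relations pass to the limit. First $s_K\le s_{K+1}$ and $\psi^K=\psi^{K+1}(\cdot\wedge s_K)$. Next $\|\psi^K\|_{3/4,t}\le K$ for all $t$, with equality at $t=s_K$ if $s_K<\infty$. The equality uses the convergence in $\kC$. It implies that $s_K>0$, and that $s_K<s_{K+1}$ when $s_K$ is finite. Also, the increments of $B$ after time $t$ are independent of $(B_u,\psi^K_u,s_K\wedge u)_{u\le t,\,K\ge1}$. So $B$ is a Brownian motion for the usual augmentation of the corresponding filtration, and the $s_K$ are stopping times.

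For fixed $r$, the quantity $\sup_{t\le s\wedge T}|\psi_t-\gamma^r_P(B+\psi)_t|$ is a continuous function of $(B,\psi,s)$. By \eqref{hyp} and Corollary \ref{corgamma}, its value at $(B,\psi^K,s_K)$ tends to $0$ in probability as $r\to0$. So if we set $\zeta:=\lim s_K$, and $X:=B+\psi^K$ on $[0,s_K]$, we obtain a solution. Finally, for $H\ge0$ bounded and Lipschitz, lower semicontinuity gives
$$\liminf\E[H(Z^n)]\ge\liminf\E[H(Z^{n,K});\,\zeta^n_K>T]\ge\E[H(X);\,s_K>T].$$
We conclude by letting $K\to\infty$.
\end{proof}

\noindent By Corollary \ref{corgamma}, the processes $X^{r_n}$ satisfy \eqref{hyp} for any sequence $r_n\to0$. This proves the existence of a solution. The convergence of $X^r$ will follow from uniqueness.

\subsection{Approximation of a solution by an It\^o process}
Let $X=B+\psi$ be any solution, and let $K\ge1$ and $r\le1$. Set $\sigma:=\zeta_K\wedge T$ and
$$R:=\big(\psi-\gamma^r_P(X)\big)(\cdot\wedge\sigma),\qquad\bar R_t:=\frac1r\int_{t-r}^tR_s\,ds .$$
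Let $\Omega_r:=\{\|R\|_{3/4}\le r^{2/5}\}$. By Corollary \ref{corgamma} and Markov's inequality,
\begin{equation}\label{Omega}
\pp[\Omega_r^c]\le CK^Cr^{1/20}.
\end{equation}
For $t\le\sigma$, define
\begin{equation}\label{defY}
Y_t:=X_t-R_t+\bar R_t=B_t+\int_0^t\big(\beta^r_s(X)+\bar R'_s\big)\,ds .
\end{equation}
On $\Omega_r$ we have
\begin{equation}\label{close}
\sup_{[0,\sigma]}|X-Y|\le r^{23/20},\qquad\sup_{[0,\sigma]}|\bar R'|\le r^{3/20}.
\end{equation}
The point is that $Y$ differs from $X$ by much less than the range $r$ of the interaction.

\subsection{Uniqueness in law}
Fix $K$ and $T$. On $[0,\sigma]$ we have $Y=S_r(B+\int_0^\cdot\eps_s\,ds)$, where
$$\eps_t:=\beta^r_t(X)-\beta^r_t(Y)+\bar R'_t .$$
By \eqref{lip}, \eqref{Omega}, \eqref{close} and Lemma \ref{lemM}, $\sup_{[0,\sigma]}|\eps|\le r^{1/10}$ with probability tending to $1$ as $r\to0$. Set
$$\widetilde Y:=S_r\Big(B+\int_0^\cdot\eps_s1_{\{s\le\sigma,\ |\eps_s|\le r^{1/10}\}}\,ds\Big).$$
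Then $\widetilde Y=Y$ on $[0,\sigma]$ with probability tending to $1$, so that $\sup_{[0,\sigma]}|X-\widetilde Y|\to0$ in probability. By Girsanov's theorem and Pinsker's inequality, the total variation distance between the laws of $\widetilde Y$ and $S_r(B)$ on $[0,T]$ is at most $Cr^{1/10}$.

Let $X'=B'+\psi'$ be another solution, with corresponding objects $\sigma'$ and $\widetilde Y'$. We can couple $\widetilde Y$ and $\widetilde Y'$ so that they agree with probability tending to $1$. By disintegration, this extends to a coupling of the stopped triples $(X,\psi,\sigma)$ and $(X',\psi',\sigma')$. Under these couplings, $\sup_{[0,\sigma\wedge\sigma']}|X-X'|\to0$ in probability as $r\to0$. They have fixed marginals, hence a limit point, under which $X=X'$ on $[0,\sigma\wedge\sigma']$.

Now $\psi$ and $\psi'$ are the almost sure limits of the same causal functionals $\gamma_P^{2^{-j}}$ of $X$ and $X'$. So they also agree on $[0,\sigma\wedge\sigma']$. If $\sigma<\sigma'$, then $\|\psi'\|_{3/4,\sigma}=\|\psi\|_{3/4,\sigma}=K$, which contradicts the definition of $\sigma'$. By symmetry $\sigma=\sigma'$. Since $K$ and $T$ are arbitrary, the two solutions have the same law.

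\subsection{Absence of explosion in the affine case}
Let $P(u)=b+\lambda u$, and let $e$ be a unit vector orthogonal to $\lambda$. Then $e\cdot R=0$, and on $[0,\sigma]$,
$$e\cdot Y_t=W_t:=e\cdot(B_t+bt).$$
We will control the occupation of discs by the local time of the real process $W$, by which we mean its occupation density.

Take $r=K^{-\nu}$, with $\nu\ge1$ so large that the bound \eqref{Omega} tends to $0$ as $K\to\infty$. Let $\theta>0$ be a small constant, depending only on $b$, $\lambda$ and $q$, to be chosen below. Let $\epsilon>0$, and for an integer $J$ set $t_j:=jT/J$ and $I_j:=[t_{j-1},t_j]$. The local time of $W$ is jointly continuous. So we can choose $J$ such that, on an event $\Omega'$ of probability at least $1-\epsilon$, it increases by at most $\theta$ at every level during each $I_j$.

For $0\le j\le J$ set $m_j:=2^jK^{1/4}$. Let $\sigma_j$ be the smallest of $\sigma$, $t_j$, the first time $|\bar R'|$ exceeds $1$, and the first time $M_r(X;[0,t])$ reaches $m_j$. Let $Y^j$ be the It\^o process which has the drift of \eqref{defY} up to time $\sigma_j$, and the drift $b$ afterwards. Then $e\cdot Y^j=W$ on $[0,T]$. For $K$ large, the drift of $Y^j$ is bounded by $D_j=C_1m_j$, where $C_1$ depends only on $b$, $\lambda$ and $q$.

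Apply Lemma \ref{lemIto} with $\rho_j=c_0/D_j$ and $\eta=1/(10\nu)$. With probability tending to $1$ as $K\to\infty$, we have for all $1\le j\le J$,
$$M_r(Y^j;I_j)\le C_0M_{\rho_j}(Y^j;I_j)+K^{1/5}.$$
On $\Omega'$, we have $M_{\rho_j}(Y^j;I_j)\le2\theta/\rho_j$, since a disc is contained in a strip. So on the intersection of these two events with $\Omega_r$, \eqref{cover} and \eqref{close} give
$$M_r(X;I_j\cap[0,\sigma_j])\le C_2\theta m_j+CK^{1/5},$$
where $C_2$ depends only on $b$, $\lambda$ and $q$. We choose $\theta=1/(4C_2)$.

Suppose that $M_r(X;[0,\sigma\wedge t_{j-1}])\le m_{j-1}=m_j/2$. Then for $K$ large, $M_r(X;[0,\sigma_j])<m_j$, and so $\sigma_j=\sigma\wedge t_j$. By induction, $M_r(X;[0,\sigma])\le2^JK^{1/4}$ on the event considered. It follows that for $K$ large,
$$\|\psi\|_{3/4,\sigma}\le T^{1/4}\sup_{[0,\sigma]}|\beta^r(X)|+\|R\|_{3/4}\le C2^JK^{1/4}<K ,$$
which means that $\zeta_K>T$. Hence $\pp[\zeta>T]\ge1-\epsilon$ for all $T$ and $\epsilon$. This completes the proof of Theorem \ref{theo1}.\hfill$\square$

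\section{Proof of Theorem \ref{theo2}}\label{sec2}
We will check \eqref{hyp} for an It\^o process which is close to the walk. We write $g=g_n$, and $\kO^*(x)$ for a quantity bounded by $Cx(\log n)^C$. An event is \emph{very likely} if its complement has probability $\kO(n^{-s})$ for every $s$.

\subsection{An expansion of the cookies}
Let $\xi$ be a geometric random variable on $\N$ with mean $g$. Define recursively $f^0:=f_n$ and
$$c_k:=\E f^k(\xi),\qquad f^{k+1}(\ell):=\frac{\E f^k(\ell+\xi)-f^k(\ell)}{g}.$$
Then
\begin{equation}\label{fk}
|f^k|_\infty\le(2/g)^k(\log n)^\alpha .
\end{equation}

\begin{lem}\label{lemexp}
For all $k$ and $j$,
\begin{equation}\label{horner}
f^k(\ell_j)=c_k+\sum_{i<j}1_{\{X_i=X_j\}}f^{k+1}(\ell_i)-gf^{k+1}(\ell_j).
\end{equation}
Under the hypotheses of Theorem \ref{theo2}, $P$ is a polynomial of degree less than $m:=[\alpha]+1$, and $c_k\to p_k$ for $k<m$.
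\end{lem}
\begin{proof}
Set $S(\ell):=\E f^k(\ell+\xi)-c_k$. By the lack of memory of $\xi$,
$$(1+g)S(\ell)-gS(\ell+1)=f^k(\ell)-c_k .$$
Hence $S(\ell+1)-S(\ell)=f^{k+1}(\ell)$. Since $S(0)=0$, we get
\begin{equation}\label{horner0}
f^k(\ell)=c_k+\sum_{i<\ell}f^{k+1}(i)-gf^{k+1}(\ell).
\end{equation}
At the earlier visits $i$ to the site $X_j$, the number $\ell_i$ takes successively the values $0,\dots,\ell_j-1$. This gives \eqref{horner}.

Let $F^k(g')$ be the average of $f^k$ under the geometric law with mean $g'$. Under this law, the average of $\sum_{i<\ell}f^k(i)$ is $g'F^k(g')$. So \eqref{horner0} gives $F^k(g+u)=c_k+uF^{k+1}(g+u)$, and therefore
$$F_n(g+u)=\sum_{k<m}c_ku^k+u^mF^m(g+u).$$
The last term tends to $0$ by \eqref{fk}. Finally, polynomials of bounded degree which converge pointwise have converging coefficients.
\end{proof}

\subsection{A discrete Tanaka formula}
We first need a rough bound on the local times.

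\begin{lem}\label{lemmax}
In any dimension $d\ge2$, it is very likely that $\max_{j\le nT}\ell_j\le(\log n)^{2\alpha+3}$.
\end{lem}
\begin{proof}
The simple random walk returns to its starting point within $nT$ steps with probability at most $1-c/\log n$. So for this walk, the bound fails with probability at most $\exp(-c'(\log n)^{2\alpha+2})$ for $n$ large. The density of the law of the excited walk with respect to the simple one, up to time $nT$, has second moment at most
$$(1+d|f_n|_\infty^2/n)^{nT}\le\exp(dT(\log n)^{2\alpha}).$$
The Cauchy--Schwarz inequality concludes the proof.
\end{proof}

\begin{lem}\label{lemdisc}
Let $r=n^{-1/30}$, and let $D_j=f^k(\ell_j)$ for some fixed $k$. Set
$$E_j:=\Big(\sum_{i<j}1_{\{X_i=X_j\}}D_i-gD_j\Big)-\Big(\frac1n\sum_{i<j}q_r\Big(\frac{X_j-X_i}{\sqrt n}\Big)D_i-h_rD_j\Big).$$
Then it is very likely that $\max_{J\le nT}|n^{-1}\sum_{j<J}E_j|=\kO^*(r)$.
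\end{lem}
\begin{proof}
Let $\Pi$ be the transition operator of the simple random walk, and let $\mathbf a$ be its potential kernel. Then $\mathbf a(0)=0$ and $(\Pi-I)\mathbf a=1_{\{0\}}$. By \cite[Theorem 4.4.4]{LL},
$$\mathbf a(y)=\frac2\pi\log|y|+\frac{2\gamma_{\rm E}+\log8}\pi+\kO(|y|^{-2}).$$
Set $N:=r\sqrt n$, and for $y\in\Z^2$,
$$\Gamma(y):=g+1-\mathbf a(y)-G_r(y/\sqrt n).$$
Since $G_r(x)=-\frac2\pi\log|x|$ for $|x|\ge r$, the choice of $g_n$ gives $\Gamma(y)=\kO(|y|^{-2})$ for $|y|\ge N$. For $|y|\le2N$ and unit vectors $e$, we have $|\Gamma(y)|\le C\log n$ and $|\Gamma(y+e)-\Gamma(y)|\le C/(1+|y|)$. Therefore
\begin{equation}\label{sums}
\sum_{|y|\le nT+1}|\Gamma(y)|=\kO^*(N^2),\qquad\sum_{|y|\le nT+1}|\Gamma(y+e)-\Gamma(y)|=\kO^*(N).
\end{equation}
Since $|\nabla^4G_r(x)|\le C(|x|+r)^{-4}$, Taylor's formula gives
$$(\Pi-I)\Gamma(y)=-1_{\{y=0\}}+n^{-1}q_r(y/\sqrt n)+w(y),\qquad\text{with }\sum_y|w(y)|\le CN^{-2}.$$
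In particular $\Pi\Gamma(0)=g-h_r+\kO(N^{-2})$. Now set
$$\Phi_j:=\sum_{i<j}\Gamma(X_j-X_i)D_i,\qquad\bar\Phi_j:=\sum_{i\le j}\Pi\Gamma(X_j-X_i)D_i .$$
We stop the walk if the bound of Lemma \ref{lemmax} is violated. Up to that time,
$$\bar\Phi_j=\Phi_j-E_j+\kO^*(N^{-2}),$$
and so
\begin{equation}\label{disctanaka}
\sum_{j<J}E_j=-\Phi_J+\sum_{j<J}(\Phi_{j+1}-\bar\Phi_j)+\kO^*(nN^{-2}).
\end{equation}
By \eqref{sums}, $\Phi_J=\kO^*(N^2)$ and $\Phi_{j+1}-\bar\Phi_j=\kO^*(N)$. Given the past, $\bar\Phi_j$ is the mean that $\Phi_{j+1}$ would have if the next step were uniform. So the conditional mean of $\Phi_{j+1}-\bar\Phi_j$ is $\kO^*(N/\sqrt n)$. By Azuma's inequality, it is very likely that the sum on the right of \eqref{disctanaka} is $\kO^*(N\sqrt n)=\kO^*(nr)$, uniformly in $J\le nT$. The other two terms are smaller.
\end{proof}

\subsection{Embedding the walk in a Brownian filtration}
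Let $B=(B^1,B^2)$ be a planar Brownian motion. The processes $B^1\pm B^2$ are independent standard Brownian motions. Let $\tau^\pm_j$ be the successive times at which they have moved by $n^{-1/2}$, and let $s^\pm_j$ be the signs of these moves. The vectors
$$\xi_j:=\tfrac12(s^+_j+s^-_j,\ s^+_j-s^-_j)$$
are the steps of a simple random walk $(S_j)$. Set $\delta:=n^{-1/3}$. The increments of $n\tau^\pm$ are i.i.d., with mean $1$ and exponential tails. So it is very likely that for all $j\le nT$,
\begin{equation}\label{skor}
|\tau^\pm_j-j/n|\le\delta,\qquad|S_j/\sqrt n-B_{j/n}|\le n^{-1/7}.
\end{equation}

Add to the initial $\sigma$-field a sequence of uniform random variables, independent of $B$, and use them to build the excited walk as follows. Let $\theta_n:=2(\log n)^\alpha/\sqrt n$. With probability $1-\theta_n$, the step $X_{j+1}-X_j$ equals $\xi_{j+1}$. Otherwise it equals $e$ with probability $\frac14+e\cdot f_n(\ell_j)/(2\theta_n\sqrt n)$. This gives the correct law. In the discrete filtration of this construction,
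$$X_j-S_j-n^{-1/2}\sum_{i<j}f_n(\ell_i)$$
is a martingale with bounded increments and conditional variances $\kO(\theta_n)$. By Freedman's inequality, it is very likely to stay below $n^{1/3}$ up to time $nT$.

The variables $X_0,\dots,X_j$ are known at time $\tau_j:=\tau^+_j\vee\tau^-_j$. So we define adapted processes by setting $D^k_t:=0$ for $t<\delta$, and
$$D^k_t:=f^k(\ell_j)1_{\{\tau_j\le t\}}\quad\text{with }j=[n(t-\delta)],\qquad\text{for }t\ge\delta .$$
By \eqref{skor}, it is very likely that these indicators all equal $1$ up to time $T+\delta$. Set
$$\Psi^k:=\int_0^\cdot D^k_s\,ds,\qquad Z:=B+\Psi^0 .$$
The preceding estimates show that it is very likely that
\begin{equation}\label{ZX}
\sup_{t\le T}\big(|Z_t-X^{(n)}(t)|+|Z_{t+\delta}-X^{(n)}(t)|\big)\le Cn^{-1/7}.
\end{equation}

\subsection{End of the proof}
Let $r=n^{-1/30}$ and $k<m$. Sum \eqref{horner} over $j<nt$ and apply Lemma \ref{lemdisc}. Then replace the sums by integrals, and $X^{(n)}$ by $Z_{\cdot+\delta}$. By \eqref{ZX}, these replacements cost $\kO^*(r^{-3}n^{-1/7})=\kO^*(r)$. So, with $A_r$ computed along $Z$, it is very likely that
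\begin{equation}\label{approx}
\sup_{t\le T}\big|\Psi^k_t-c_kt-(A_r\Psi^{k+1})_t\big|\le n^{-1/40}.
\end{equation}
The left-hand side is always $\kO(n)$. So this bound also holds in every $L^p$, up to a constant.

Fix $K$, and let $\sigma:=\zeta_K\wedge T$, where $\zeta_K$ is associated to $\psi=\Psi^0$. Let $A$ be the operator associated to $Z^K$, and set
$$R^k:=\big(\Psi^k-c_k\,\id-A\Psi^{k+1}\big)(\cdot\wedge\sigma).$$
By \eqref{fk}, $\|\Psi^k\|_1\le(\log n)^\alpha$ for $n$ large. Using \eqref{approx}, and \eqref{Arate} with $\kappa=1$ and $\kappa'=3/4$, we see that $\sup|R^k|$ is $\kO(n^{-1/70})$ in every $L^p$. By \eqref{Abound}, $[R^k]_{9/10,p}=\kO^*(1)$. By interpolation, $[R^k]_{4/5,p}\to0$ for every $p$. Since $A$ is linear and causal, we have on $[0,\sigma]$,
$$\Psi^0=\sum_{k<m}c_k\,\gamma_k(Z^K)+\sum_{k<m}A^kR^k+A^m\Psi^m .$$
By \eqref{fk} and the choice of $m$, $\|\Psi^m\|_1$ tends to $0$ uniformly. So by \eqref{Abound} the last two terms tend to $0$ in probability for $\|\cdot\|_{3/4}$. Since $c_k\to p_k$, Corollary \ref{corgamma} shows that \eqref{hyp} holds.

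By Proposition \ref{propcomp} and uniqueness, $Z$ converges up to explosion to the solution of \eqref{EDS}. By \eqref{ZX}, so does $X^{(n)}$.\hfill$\square$

\section{Proofs of Corollary \ref{cor1} and Proposition \ref{prop3}}\label{seccor}
\subsection{Proof of Corollary \ref{cor1}}
In the three cases, we only have to compute the limit of $F_n(g_n+u)$.

(i) Let $\kE$ be a standard exponential random variable, and let $a=\log(1+1/(g_n+u))$. Then $\xi=[\kE/a]$ is geometric with mean $g_n+u$. Denoting the fractional part by $\{\cdot\}$, we have
$$\xi=g_n\kE+(u+\tfrac12)\kE-\{\kE/a\}+\kO(\kE/g_n).$$
The function $\varphi$ is differentiable almost everywhere, and $\E\varphi(\kE)=0$. By dominated convergence,
$$F_n(g_n+u)=g_n\E[\varphi(\xi/g_n)-\varphi(\kE)]=\E\big[\varphi'(\kE)\big((u+\tfrac12)\kE-\{\kE/a\}\big)\big]+o(1).$$
As $a\to0$, the function $x\mapsto\{x/a\}$ converges weakly to $1/2$. So the limit is $b+\lambda u$.

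(ii) Here $F_n(g_n+u)=b+\lambda u(1+g_n)/(1+g_n+u)$.

(iii) The polynomials $x^i(1+x)^{k-i}$, $0\le i\le k$, form a basis of the polynomials of degree at most $k$. So we can define $f_n$, supported on $\{0,\dots,k\}$, by
$$\sum_{i\le k}f_n(i)x^i(1+x)^{k-i}=(1+g_n)^{k+1}P(x-g_n).$$
Then $|f_n|_\infty=\kO(g_n^{2k+1})$, and
$$F_n(g_n+u)=P(u)\Big(\frac{1+g_n}{1+g_n+u}\Big)^{k+1}\to P(u).\eqno\square$$

\subsection{Proof of Proposition \ref{prop3}}
Identity \eqref{horner} holds for any $g>0$. We use it with $k=0$ and with the constant $g$ of the proposition. Setting $D_j=f^1(\ell_j)$, it reads
$$f_n(\ell_j)=F_n(g)+E_j,\qquad E_j:=\sum_{i<j}1_{\{X_i=X_j\}}D_i-gD_j .$$
We repeat the proof of Lemma \ref{lemdisc}, taking for $\Gamma$ the Green function of the simple random walk. Then $(\Pi-I)\Gamma=-1_{\{0\}}$ and $\Pi\Gamma(0)=g$, so \eqref{disctanaka} holds without error term. By \cite[Theorem 4.3.1]{LL},
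$$\Gamma(y)\le C(1+|y|)^{2-d},\qquad|\Gamma(y+e)-\Gamma(y)|\le C(1+|y|)^{1-d}.$$
At most $nT+1$ sites are visited, so Lemma \ref{lemmax} gives $\Phi_J=\kO^*(n^{2/d})$ and $\Phi_{j+1}-\bar\Phi_j=\kO^*(n^{1/d})$. As before, it is then very likely that
$$\max_{J\le nT}\Big|\frac1n\sum_{j<J}E_j\Big|=\kO^*(n^{1/d-1/2}),$$
and this tends to $0$ since $d\ge3$. The martingale part of $X^{(n)}$ converges to Brownian motion by the martingale invariance principle.\hfill$\square$

\section{Proof of Theorem \ref{theo3}}\label{sec3}
For $c>0$ and a path $\omega$, set $\omega^c_t:=\omega_{ct}/\sqrt c$. A change of variables and the identity $h_{r/\sqrt c}=h_r+\frac1\pi\log c$ show that for admissible $Z$,
\begin{equation}\label{scaling}
\gamma_P(Z)_{ct}=c\,\gamma_{P(\cdot+\frac1\pi\log c)}(Z^c)_t .
\end{equation}

\begin{lem}\label{lemvar}
If $P$ is not constant, then $\gamma_P(B)$ a.s. has infinite variation on $[0,T]$.
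\end{lem}
\begin{proof}
We may assume that $P$ is real-valued. Fix $0<s<t$. Almost surely $B_t\notin B[0,s]$. Moreover $\beta^r_u(B)$ only involves the times at which $B$ is within distance $r\deg P$ of $B_u$. Hence near time $t$, the process $\gamma_P(B)$ has the same increments as $\gamma_P(B_{s+\cdot}-B_s)_{\cdot-s}$. So the existence and the value of its left derivative at $t$ depend only on the increments of $B$ on $[s,t]$.

Let $s\uparrow t$ and apply Blumenthal's law to the time-reversed motion. Either a finite left derivative a.s. does not exist, or it is a.s. equal to a constant $\mu(P)$. By the same shift, this alternative and the constant do not depend on $t$.

The polynomials for which the derivative exists form a vector space, on which $\mu$ is linear, and $\mu(1)=1$. By \eqref{scaling}, this space and the form $\mu$ are invariant under all translations $P\mapsto P(\cdot+a)$. Suppose that the space contains a nonconstant polynomial. Taking finite differences, it contains the polynomial $u$. Then $\mu(u)=\mu(u+1)=\mu(u)+1$, which is absurd.

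So by Fubini's theorem, $\gamma_P(B)$ is a.s. nondifferentiable at almost every time. It cannot have finite variation.
\end{proof}

\noindent\textit{Singularity.} Let $P$ be nonconstant. Let $Q$ be the law of $X|_{[0,T]}$ on $\{\zeta>T\}$, and suppose that it is not singular with respect to the law of $B$. Then some probability measure $Q'$ is absolutely continuous with respect to both. Let $\pp'$ have density $(dQ'/dQ)(X)1_{\{\zeta>T\}}$ with respect to $\pp$.

By Girsanov's theorem, $B$ is a semimartingale under $\pp'$. Since $B=X-\gamma_P(X)$ is adapted to the completed filtration of $X$, it is a semimartingale for this filtration too, by Stricker's theorem. So is $X$, because its law $Q'$ is absolutely continuous with respect to Wiener measure. Thus $\gamma_P(X)$ is a continuous semimartingale under $\pp'$. Being H\"older of order $3/4$, it has zero quadratic variation, and hence finite variation. But $\gamma_P$ is the limit of the same functionals $\gamma_P^{2^{-j}}$ under $Q$ and under Wiener measure, so this contradicts Lemma \ref{lemvar}.

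\vspace{0.2cm}
\noindent\textit{Distinct polynomials.} Suppose that $P\ne\widetilde P$ give the same law. Let $\sigma>0$ be the first time at which the $3/4$-H\"older seminorm of $\gamma_P(X)$ or of $\gamma_{\widetilde P}(X)$ reaches $1$. The processes $X-\gamma_P(X)$ and $X-\gamma_{\widetilde P}(X)$, stopped at $\sigma$, are both martingales in the filtration of $X$. Their difference is H\"older of order $3/4$, so it vanishes. Thus $\gamma_{P-\widetilde P}(X)=0$ on $[0,\sigma]$.

Now let $Z:=B+\psi(\cdot\wedge\zeta_1)$. For $c\le1$ the processes $Z^c$ are $1$-admissible, so the variables $\gamma_j(Z^c)_1$ are bounded in $L^1$ by Corollary \ref{corgamma}. Let $k$ be the degree of $P-\widetilde P$. By \eqref{scaling},
$$\frac{\gamma_{P-\widetilde P}(Z)_c}{c\,(\frac1\pi\log c)^k}$$
converges in probability, as $c\to0$, to the leading coefficient of $P-\widetilde P$. This coefficient is not zero, which is a contradiction.\hfill$\square$

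\begin{rem}
\emph{The degree of $P$ was restricted only in the proof that $\zeta=\infty$. There, the local time of the transverse coordinate bounds $M_\rho$ by a small multiple of $1/\rho$ over short times. This is just enough to keep a drift which is linear in the local time below the critical size $1/\rho$. For a polynomial of degree $k$ one would need to bound $M_\rho$ by a small multiple of $\rho^{-1/k}$, which we have not been able to do. It would also be interesting to find planar analogues of the criteria of \cite{RS1} for recurrence and for nonzero speed.}
\end{rem}

\end{document}
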